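\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{ass}[subsubsection]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\rmU}{\mathrm{U}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
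\newcommand{\bbD}{\mathbb{D}}
\newcommand{\Qlbar}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\fka}{\mathfrak{a}}
\newcommand{\fkb}{\mathfrak{b}}
\newcommand{\fkc}{\mathfrak{c}}
\newcommand{\fkp}{\mathfrak{p}}
\newcommand{\fkq}{\mathfrak{q}}
\newcommand{\sfH}{\mathsf{H}}

\title{Flach classes on unitary Shimura varieties and the Bloch--Kato conjecture at near-central points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the rank part of the Bloch--Kato conjecture at $s=0$ and $s=1$ for regular algebraic conjugate self-dual cuspidal representations of $GL_n$ over a CM field, with $n\geq3$ odd. We assume that the monodromy group contains a regular unipotent element, and we impose a local condition at the places with non-zero monodromy operator. The weight and the prime $\ell$ are arbitrary, the $L$-value need not be critical, and there is no hypothesis on the residual representation. The proof rests on new classes in the motivic cohomology of even dimensional unitary Shimura varieties, whose boundaries are supersingular cycles.
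\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main Theorem}
In this paper we construct classes in the motivic cohomology of unitary Shimura varieties of any even dimension, and we use them to compute Selmer groups. For a quaternionic Shimura variety of even dimension $g$, Zhou \cite{Zho} showed that the supersingular locus produces classes in the motivic cohomology $\rmH^{g+1}_{\calM}(-,g/2+1)$ of the special fiber, and that these classes realize level raising. He suggested that this geometry should bear on the Bloch--Kato conjecture at non-central points, as its odd dimensional counterpart does at the center \cite{LT,LTXZZ}. We obtain such an application in arbitrary odd rank. Our classes have the same motivic degree as Zhou's, but they live on the generic fiber, and the supersingular cycles appear as their boundaries.

Let $E$ be a CM field with maximal totally real subfield $F$. Let $n\geq3$ be odd and let $\Pi$ be a regular algebraic cuspidal automorphic representation of $GL_n(\A_E)$ with $\Pi^c\cong\Pi^\vee$. Fix a prime $\ell$ and an isomorphism $\Qlbar\cong\C$. We write
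$$\rho:G_E\rightarrow GL_n(\Qlbar)$$
for the associated semisimple Galois representation, normalized so that $L(s,\rho)=L(s,\Pi)$. It is pure of weight $0$ and satisfies local-global compatibility at all finite places \cite{Car1,Car2}. Let $\Sigma$ be the finite set of places $w$ at which the Weil--Deligne representation of $\Pi_w$ has non-zero monodromy operator.

By \cite{JS}, $L(s,\Pi)$ and $L(s,\Pi^\vee)$ do not vanish at $s=1$. The parameter of $\Pi$ at an infinite place has the form $\bigoplus_j(z/\bar z)^{a_j}$ with distinct integers $a_j$. The functional equation shows that $\ord_{s=0}L(s,\Pi)$ is the number $r(\Pi)$ of infinite places at which some $a_j$ is zero. The points $s=0,1$ are critical exactly when $r(\Pi)=0$. We say that $\Pi$ has \emph{minimal weight} if the $a_j$ are everywhere the integers with $|a_j|\leq(n-1)/2$; in that case $r(\Pi)=[F:\Q]$. Our main result verifies the prediction of \cite{BK,FPR} for the dimensions of the two Selmer groups.

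\begin{thm}\label{thm:main}
Suppose that

(1) the Zariski closure of $\rho(G_E)$ contains a regular unipotent element of $GL_n$;

(2) for $w\in\Sigma$, the factor $L(s,\Pi_w)$ has no pole at $s=0$.

\noindent Then
$$\rmH^1_f(E,\rho)=0\qquad\text{and}\qquad\dim\rmH^1_f(E,\rho^\vee(1))=\ord_{s=0}L(s,\Pi).$$
If only (1) holds, then $\dim\rmH^1_f(E,\rho)\leq-\sum_{w\in\Sigma}\ord_{s=0}L(s,\Pi_w)$.
\end{thm}

Condition (1) holds for every $\ell$ if $\Pi$ is a twist of the Steinberg representation at one place. It also holds whenever the monodromy group contains $SL_n$ or $SO_n$. Condition (2) holds at $w$ if $\Pi_w$ is square integrable. Thus both are automatic for symmetric powers, which are automorphic by \cite{NT2}, and we obtain the following.

\begin{cor}\label{cor:sym}
Let $\rho_0$ be an $\ell$-adic representation attached to a non-CM regular algebraic cuspidal representation of $GL_2(\A_F)$. Let $\chi$ be a Hecke character of $E$ which is trivial on $\A_F^\times$, and let $j\geq1$. Then the conclusion of Theorem \ref{thm:main} holds for $\rho=(\Sym^{2j}\rho_0\otimes\det\rho_0^{-j})|_{G_E}\otimes\chi$.
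\end{cor}

\begin{rem}
The prototype of Theorem \ref{thm:main} is Flach's theorem on the symmetric square of an elliptic curve \cite{Fla}. The Taylor--Wiles method now gives the vanishing of \emph{adjoint} Selmer groups in great generality \cite{NT1,AHTW}. This concerns the case $\chi=1$ of Corollary \ref{cor:sym}, but a general $\rho$ is not a summand of an adjoint representation of the kind treated there. For $n=3$ and $F=\Q$ there is an Euler system \cite{LSZ}. To apply such a system at a non-critical point one must know that its $\ell$-adic realization is non-zero there, which is not known to follow from $L(1,\Pi)\neq0$. We know of no earlier result at these non-critical points for general $\Pi$.
\end{rem}

\begin{rem}
We do not prove that $\rmH^1_f(E,\rho^\vee(1))$ is spanned by motivic classes, nor any formula for the leading term. The method does not apply to even $n$. Among the results that we quote, those of \cite{Rau}, \cite{XZ} and \cite{KMSW} are taken from preprints. The last of these, Arthur's multiplicity formula, is not needed when $\Pi$ has minimal weight.
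\end{rem}

\subsection{Proof of main result and Flach classes}
Let $X$ be a compact unitary Shimura variety over $E$ of signature $(2k,1)$, with good reduction outside a finite set $S$; see \S\ref{sec:geometry} for the precise setting. At an inert prime $\fkp$ its supersingular locus has dimension $k$. The components are parametrized by a Shimura set $\Sh_0$ for a definite unitary group, so a function $f$ on $\Sh_0$ defines a cycle $Y_\fkp(f)$ on the special fiber. Let $\calA$ be the space of functions spanned by the automorphic representations whose partial standard $L$-function is holomorphic and non-zero at $s=1$.

Put $\sfH=\rmH^{2k}(X_{\overline E},\Qlbar(k))$. We call a Galois representation \emph{small} if an open subgroup acts by scalars on each of its irreducible subquotients. Let $\overline\sfH$ be the quotient of $\sfH$ by its largest small subrepresentation.

\begin{thm}\label{thm:flach}
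Suppose that Assumption \ref{ass:field} is satisfied. For all but finitely many primes $\fkp\mid p$ of $F$ which are inert in $E$ and of degree one, and for every $f\in\calA$, there is a class
$$\kappa_\fkp(f)\in\rmH^{2k+1}_{\calM}(X,\Q(k+1))\otimes\C$$
with the following property. For every $\ell\neq p$, its Abel--Jacobi image in $\rmH^1(E,\overline\sfH(1))$ lies in $\rmH^1_f$ at all finite places outside $S\cup\{\fkp\}$, and its residue at $\fkp$ is the cycle class of $Y_\fkp(f)$.
\end{thm}

Classes of this kind were found by Flach \cite{Fla} and Mildenhall \cite{Mil} on the square of a modular curve, using modular units. Wang \cite{Wan1,Wan2} constructed analogues on some compact Shimura surfaces. Theorem \ref{thm:main} follows from Theorem \ref{thm:flach} by Flach's duality argument, together with the theorem of Xiao--Zhu \cite{XZ} on the classes of supersingular cycles. To treat all weights, we add an induced representation to $\Pi$ so that the sum has minimal weight.

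We now describe the construction. Consider the Kudla--Rapoport cycles attached to $k+1$ special homomorphisms whose hermitian matrix $T$ is divisible by $\fkp$. A non-degenerate hermitian space of dimension $2k+1$ has no isotropic subspace of dimension $k+1$. It follows that the $\fkp$-primitive part of such a cycle, defined by M\"obius inversion, is supported in the fiber at $\fkp$. For suitable $T$ it is a cycle $Y_\fkp(f)$.

Modulo cycles which are invisible in $\overline\sfH$, the generating series of the special cycles on the integral model is a holomorphic automorphic form on $\rmU(k+1,k+1)$. We deduce this from Raum's theorem on the generic fiber \cite{Rau} by the embedding trick of \cite{YZZ,Kud,HM}. The main new observation is that, in weight $2k+1$, passing to $\fkp$-primitive parts is an orthogonal projection $e_\fkp$. For $\fkq\neq\fkp$ the product $e_\fkp e_\fkq$ kills the series, because its coefficients would be supported in two different fibers. Since spaces of cusp forms are finite dimensional, almost every $e_\fkp$ kills the series. So the supersingular cycles are rationally trivial on the integral model, and the rational equivalences are the classes $\kappa_\fkp(f)$.

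\subsection{Outline of paper}
In \S2 we define the integral models and their special cycles, and we compute the primitive parts. In \S3 we study the generating series and show that the supersingular cycles are boundaries. In \S4 we pass to Galois cohomology and prove the two theorems. The Appendix contains a criterion for an Abel--Jacobi class to be crystalline.

\subsection{Notations}
\begin{itemize}
\item $G_L$ is the absolute Galois group of a field $L$, and $\eta$ is the quadratic character of $E/F$. A prime of $F$ inert in $E$ is identified with the prime above it.
\item $\rmH^1_e\subset\rmH^1_f\subset\rmH^1_g$ are the local conditions of \cite{BK}. At places prime to $\ell$ they are zero, the unramified classes and all classes respectively. Local duality exchanges $\rmH^1_e$ and $\rmH^1_g$, and preserves $\rmH^1_f$.
\item Chow groups have rational coefficients, and a subscript $\C$ denotes extension of scalars. Our stacks are Deligne--Mumford stacks, which become schemes after adding an auxiliary level. We use intersection theory as in \cite{Ful,Vis}.
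\item A hermitian $\calO_E$-lattice $L$ is \emph{$\fkb$-modular}, for an ideal $\fkb$ of $\calO_F$, if its dual is $\fkb^{-1}L$.
\end{itemize}

\section{Geometry of unitary Shimura varieties and special cycles}\label{sec:geometry}

\subsection{Basics on unitary Shimura varieties}
Fix $k\geq1$ and put
$$N=2k+1,\qquad m=k+1.$$
Let $S$ be a finite set of finite places of $F$, possibly empty, and put $\calO=\calO_E[1/S]$. Until \S\ref{sec:reductions} we make the following assumption.

\begin{ass}\label{ass:field}
(1) $F\neq\Q$, and $E$ contains an imaginary quadratic field $E_0$ in which $2$ and the primes below $S$ split.

(2) If a rational prime ramifies in $E$, then the places of $F$ above it split in $E$.
\end{ass}

In particular $E/F$ is unramified at all finite places. Fix an embedding $\tau:E\rightarrow\C$, and let $\Phi$ be the set of embeddings which agree with $\tau$ on $E_0$. Fix a prime $\fkc$ of $F$ inert in $E$. By the product formula there is a hermitian space $V$ of dimension $N$ which has signature $(N-1,1)$ at $\tau$, is positive definite at the other infinite places, and contains a $\fkc$-modular lattice $L$. Let $K=\prod_vK_v\subset\rmU(V)(\A_{F,f})$ be a compact open subgroup which stabilizes $L$ and is the full stabilizer at each $v\notin S$. The Shimura variety $\Sh_K(V)$ is proper of dimension $2k$ over $E$.

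\subsection{Moduli interpretation and integral models}
We use the moduli problem of \cite{RSZ}. As we need all primes outside $S$, we write the signature condition in a form which is insensitive to ramification over $\Q$, following the use of the ideal $J_\Phi$ in \cite{How}.

For an $\mathrm{Aut}(\C/\tau E)$-stable set $\Psi$ of embeddings of $E$, let $J_\Psi\subset\calO_E\otimes_\Z\calO$ be the common kernel of the maps $\varphi\otimes\tau$, $\varphi\in\Psi$. The ring $\calO_E\otimes\Z_p$ is a product of monogenic $\Z_p$-algebras. So locally $\calO_E\otimes\calO$ is the quotient of a polynomial ring by a monic polynomial, and $J_\Psi$ is generated by the monic factor belonging to $\Psi$. The following facts are therefore true after any base change: $J_\Psi$ is locally a direct summand over the base; its annihilator is the ideal of the complement of $\Psi$; and for $\Psi\subset\Psi'$, the quotient $J_\Psi/J_{\Psi'}$ is invertible over $(\calO_E\otimes\calO)/J_{\Psi'-\Psi}$. Since $E/F$ is unramified, we have $(\calO_E\otimes\calO)/J_{\{\tau,\bar\tau\}}=\calO\times\calO$.

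All abelian schemes below carry an action of $\calO_E$ and a polarization whose Rosati involution induces complex conjugation. Let $\calX_0$ be the stack over $\calO$ of such $(A_0,\lambda_0)$ of dimension $[F:\Q]$, with $\ker\lambda_0=A_0[\fka]$ and with Hodge filtration $J_\Phi D_0\subset D_0:=\rmH_1^{\mathrm{dR}}(A_0)$. Here we fix an ideal $\fka\subset\calO_F$ for which the stack is non-empty, and a similarity class for the rational homology, as in \cite{RSZ}. The stack $\calX_0$ is proper and \'etale over $\calO$.

Let $A$ have dimension $N[F:\Q]$. Then $D=\rmH_1^{\mathrm{dR}}(A)$ is locally free of rank $N$ over $\calO_E$ tensored with the structure sheaf, and
$$Q:=J_{\Phi-\{\tau\}}D/J_{\Phi\cup\{\bar\tau\}}D=Q_\tau\oplus Q_{\bar\tau}$$
is a sum of two vector bundles of rank $N$. Let $\calX(1)$ classify a point of $\calX_0$ together with $(A,\lambda)$, such that $\ker\lambda=A[\fka\fkc]$ and the Hodge filtration satisfies
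\begin{equation}\label{eq:signature}
J_{\Phi\cup\{\bar\tau\}}D\subset\Fil\subset J_{\Phi-\{\tau\}}D,\qquad\Fil/J_{\Phi\cup\{\bar\tau\}}D=\mathcal L\oplus\calH,
\end{equation}
with subbundles $\mathcal L\subset Q_\tau$ and $\calH\subset Q_{\bar\tau}$ of ranks $1$ and $N-1$. In characteristic $0$ this is the usual signature condition. We define line bundles
$$Q_0=J_\Phi D_0/J_{\Phi\cup\{\bar\tau\}}D_0,\qquad\calN=\Hom(Q_0,Q_{\bar\tau}/\calH).$$

\begin{prop}\label{prop:model}
(1) $\calX(1)$ is smooth and proper over $\calO$, with tangent bundle $\Hom(\calH,Q_{\bar\tau}/\calH)$.

(2) An $\calO_E$-linear homomorphism $x:A_0\rightarrow A$, or such a homomorphism of $p$-divisible groups, lifts along a square-zero thickening if and only if the section of $\calN$ induced by its crystalline realization vanishes.
\end{prop}
\begin{proof}
We apply Grothendieck--Messing theory over Artinian bases. After scaling $\lambda$ by an element of $F$, it induces a perfect alternating pairing on $D$. The two outer terms in the chain of (\ref{eq:signature}) are exact annihilators of each other. So $Q_\tau$ and $Q_{\bar\tau}$ are isotropic and in perfect duality, and $\Fil$ is isotropic exactly when $\mathcal L=\calH^\perp$. Deformations thus correspond to lifts of $\calH$, which gives smoothness and the tangent bundle. The homomorphism $x$ lifts if and only if it carries $J_\Phi D_0$ into $\Fil$. The image of $J_\Phi D$ in $Q$ is $Q_{\bar\tau}$, so this is the condition in (2).

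By flatness, properness can be tested on discrete valuation rings of generic characteristic $0$. If the semi-abelian reduction of $A$ had a toric part, then by Raynaud's uniformization every embedding of $E$ would occur in $\mathrm{Lie}\,A$. This is false as $F\neq\Q$.
\end{proof}

Let $u\in S$ split as $w\bar w$. At a point of $\calX(1)$ with the same residue characteristic as $u$, the groups $A_0[w^\infty]$ and $A[w^\infty]$ are both \'etale, after exchanging $w$ and $\bar w$ if necessary. Here we use Assumption \ref{ass:field} (1) and that $S$ is inverted in $\calO$. The $\bar w$-parts are their duals. Hence the local system $\Hom_{\calO_E}(T_uA_0,T_uA)$ extends over $\calX(1)$, and level structures at $S$ define a finite \'etale cover
$$\calX\rightarrow\calX(1),\qquad X:=\calX_E=\Sh_K(V)\times_E\calX_{0,E}.$$
We refer to \cite{RSZ} for the description of the generic fiber. We write $\calX_v$ for the fiber at a prime $v$ of $\calO$.

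Let $\Lambda$ be a totally positive definite $\fkc$-modular lattice; these exist in every even rank. The same construction applies to $L^\sharp=L\oplus\Lambda$. If $K^\sharp_S\supset K_S\times1$, then $A\mapsto A\times(A_0\otimes\Lambda)$ defines a morphism
\begin{equation}\label{eq:embedding}
i:\calX\rightarrow\calX^\sharp
\end{equation}
under which $\calN$ pulls back to $\calN$.

\subsection{Special cycles}
The module $\Hom_{\calO_E}(A_0,A)$ carries the positive definite hermitian form $\lambda_0^{-1}\circ y^\vee\circ\lambda\circ x$. Let $T$ be a totally positive semidefinite hermitian form on $E^m$, and let $M\subset E^m$ be an $\calO$-lattice. Let $\calZ(T,M)$ classify a point of $\calX$ together with an $\calO$-linear map
$$x:M\rightarrow\Hom_{\calO_E}(A_0,A)\otimes_{\calO_E}\calO$$
which pulls back the hermitian form to $T$. Each connected component is finite and unramified over $\calX$.

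The obstruction in Proposition \ref{prop:model} (2) is $\calO_E$-linear in $x$, where $\calO_E$ acts on $\calN$ through the conjugate of the structure map. It therefore gives a surjection from the dual of the rank $m$ bundle $\calE=\Hom_\calO(M,\calN)$ onto the conormal sheaf of $\calZ(T,M)\rightarrow\calX$. This embeds the normal cone in $\calE$. Intersecting with the zero section gives a virtual class in $\Ch_k(\calZ(T,M))$; note that $\calX$ has Krull dimension $2k+1$.

The level structure gives a locally constant function $x_S:\calZ(T,M)\rightarrow K_S\backslash V_S^m$. For a $K_S$-invariant Schwartz function $\phi$ on $V_S^m$, we write
$$Z(T,M,\phi)\in\Ch_k(\calZ(T,M))_\C$$
for the virtual class multiplied by $\phi(x_S)$. It is supported on finitely many components, and we use the same symbol for its image in $\Ch^m(\calX)_\C$. On $X$ it is the pullback of Kudla's weighted special cycle, including the usual power of $c_1(\calN)$ when $T$ is singular.

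We have $\Hom(A_0,A\times(A_0\otimes\Lambda))=\Hom(A_0,A)\oplus\Lambda$, and the obstruction only sees the first summand. Refined pullbacks defined by normal cones commute with each other \cite[Theorem 6.4, Example 17.6.4]{Ful}. So whenever $\phi\otimes\phi'$ is $K_S^\sharp$-invariant,
\begin{equation}\label{eq:pullback}
i^*Z^\sharp(T,M,\phi\otimes\phi')=\sum_{y:M\rightarrow\Lambda\otimes\calO}\phi'(y)\,Z(T-T(y),M,\phi).
\end{equation}
Here $T(y)$ is the form pulled back by $y$.

\subsection{Primitive parts}
A prime $\fkp$ of $F$ will be called \emph{good} if it is inert in $E$, if $F_\fkp=\Q_p$, and if $p$ is odd, unramified in $E$ and not below $S\cup\{\fkc\}$. Suppose that $T$ is divisible by $\fkp$ on $M$. We set
$$P_\fkp Z(T,M,\phi)=\sum_{M\subset M'\subset\fkp^{-1}M}\mu(M'/M)\,Z(T,M',\phi),$$
where $\mu(\mathbb F_{p^2}^{\,j})=(-1)^jp^{j(j-1)}$ is the M\"obius function of the lattice of subspaces. Each $\calZ(T,M')$ is closed in $\calZ(T,M)$, so this is a class on $\calZ(T,M)$.

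If $T$ is non-singular, the generic fiber of $\calZ=\calZ(T,M)$ has dimension $k-1$. Then every subvariety of dimension $k+1$ is vertical, and there is a canonical decomposition
\begin{equation}\label{eq:decomposition}
\Ch_k(\calZ)=\{\text{horizontal $k$-cycles}\}\oplus\bigoplus_v\Ch_k(\calZ_v).
\end{equation}

\begin{lem}\label{lem:primitive}
Let $\fkp$ be good and let $T$ be divisible by $\fkp$ on $M$.

(1) If $T$ is singular, then $P_\fkp Z(T,M,\phi)=0$.

(2) If $T$ is non-singular, then $P_\fkp Z(T,M,\phi)$ lies in the summand $\Ch_k(\calZ_\fkp)_\C$ of (\ref{eq:decomposition}).

(3) If $T$ is also divisible on $M$ by a good prime $\fkq\neq\fkp$, then $P_\fkq P_\fkp Z(T,M,\phi)=0$.
\end{lem}
\begin{proof}
(1) By positivity, $x$ kills the radical of $T$. So $Z(T,M',\phi)$ depends only on the image of $M'$ modulo the radical. That image depends only on $M'/M+U$, where $U\neq0$ is the subspace of $\fkp^{-1}M/M$ cut out by the radical. For every subspace $W_1\supset U$ we have $\sum_{W+U=W_1}\mu(W)=0$ by Weisner's identity.

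(2) We must show that the class vanishes over $\calO[1/\fkp]$. There the bundles $\calE$ for $M$ and $M'$ agree, and Proposition \ref{prop:model} (2) shows that $\calZ(T,M')$ is open and closed in $\calZ(T,M)$. So the class is $Z(T,M,\phi)$ times a locally constant function. Its value at a geometric point is $\sum_{M\subset M'\subset M_x}\mu(M'/M)$, where $M_x\subset\fkp^{-1}M$ is the largest lattice to which $x$ extends. This sum is zero unless $M_x=M$.

At such a point, $\Hom_{\calO_E}(A_0,A)\otimes\calO_{E,\fkp}$ embeds isometrically, with torsion-free cokernel, in a self-dual hermitian lattice of rank $N$. In characteristic different from $p$ one uses the Tate modules at $\fkp$. In characteristic $p$ one uses the Tate modules of a lift to characteristic $0$; all homomorphisms $A_0[\fkp^\infty]\rightarrow A[\fkp^\infty]$ lift, by Proposition \ref{prop:model} (2). If $M_x=M$, then $M/\fkp M$ is an isotropic subspace of dimension $k+1$ in a non-degenerate space of dimension $2k+1$. This is impossible.

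(3) We may assume $T$ non-singular. By (2), the class lies both in the summand at $\fkp$ and in the summand at $\fkq$.
\end{proof}

\subsection{Supersingular cycles}\label{sec:supersingular}
Let $\fkp$ be good. We recall the uniformization of the supersingular locus of $\calX_\fkp$ from \cite{VW}, \cite{KR} and \cite[\S2.7, \S13]{LZ}. Let $V'$ be the totally positive definite hermitian space which agrees with $V$ at the finite places other than $\fkp$. Call a lattice in $V'_\fkp$ a \emph{vertex} if it is $\fkp$-modular. Let $L'\subset V'$ be a lattice which agrees with $L$ away from $\fkp$ and is a vertex at $\fkp$, and let $K'=K^\fkp\times\mathrm{Stab}(L'_\fkp)$.

The irreducible components of the reduced Rapoport--Zink space have dimension $k$ and are indexed by the vertices. An element of $V'_\fkp$ is a homomorphism along the whole of a component if and only if it lies in the corresponding vertex. So, over each point of $\calX_0(\Fpbar)$, the components of the supersingular locus are indexed by
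$$\Sh'=\rmU(V')(F)\backslash\rmU(V')(\A_{F,f})/K'.$$
For a function $f$ on $\Sh'$, let $Y_\fkp(f)$ be the sum of all the components with coefficients given by $f$.

\begin{prop}\label{prop:vertical}
Suppose that $M_\fkp$ is $\fkp$-modular for $T$. Then $P_\fkp Z(T,M,\phi)$ is a positive multiple of $Y_\fkp(r_{T,M,\phi})$, where
$$r_{T,M,\phi}(g)=\sum_{x:M\rightarrow gL'\otimes\calO,\ T(x)=T}\phi(g_S^{-1}x).$$
\end{prop}
\begin{proof}
We first show that, for every $M'$, the non-supersingular part of $\calZ(T,M')_\fkp$ has dimension less than $k$. Take a non-supersingular $\Fpbar$-point. Let $\bbD$ be the module of homomorphisms between the $\bar\tau$-parts of the Dieudonn\'e modules of $A_0$ and $A$. It has rank $N$, and $\bbD/p=\Hom(Q_0,Q_{\bar\tau})$. The square of Frobenius induces a semilinear automorphism $\varphi$ of $\bbD[1/p]$.

By the signature condition, the pullback by Frobenius of the analogous module for $\tau$ is a lattice $\bbD'$ which differs from each of $\bbD$ and $\varphi^{-1}\bbD$ by colength one, in the same direction. As the point is not supersingular, $\varphi\bbD\neq\bbD$. Hence the Hodge slopes of $\varphi$ are $(-1,0,\dotsc,0,1)$, and $\bbD'\supset\bbD\cap\varphi^{-1}\bbD$. The last inclusion shows that
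$$\Hom_{\calO_E}(A_0[\fkp^\infty],A[\fkp^\infty])=\bbD^{\varphi=1}.$$
The sum of the negative Newton slopes is a negative integer, so it equals $-1$ by Mazur's inequality. Thus the break points on both sides of slope $0$ lie on the Hodge polygon. By \cite[Theorem 1.6.1]{Kat}, the slope $0$ part of $\bbD$ is a unit-root direct summand. Therefore $\bbD^{\varphi=1}\otimes_{\calO_{E,\fkp}}\Fpbar$ injects into $\bbD/p$.

Our point lies on $\calZ(T,M'')$ for a lattice $M''\supset M'$ on which $x$ is primitive at $\fkp$, and there are finitely many possible $M''$. By what we have shown, $x(M'')$ spans a subspace of dimension $m$ in $\Hom(Q_0,\calH)$. By Proposition \ref{prop:model}, the tangent space of $\calZ(T,M'')_\fkp$ at the point has dimension $2k-m=k-1$. This proves the claim.

If $M'\supsetneq M$, then $T$ is not divisible by $\fkp$ on $M'$, so $x(M')$ lies in no vertex. Thus $\calZ(T,M')_\fkp$ has dimension less than $k$, and only $M'=M$ contributes in Lemma \ref{lem:primitive} (2). Near its fiber at $\fkp$, the stack $\calZ(T,M)$ has the expected dimension $k$, so its virtual class is its fundamental cycle there. The components in this fiber come from the pairs consisting of $x$ and a vertex containing $x(M)$. By Witt's theorem, $\rmU(V')(F_\fkp)$ permutes these local pairs transitively, so all the multiplicities are equal.
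\end{proof}

The set $\Sh'$ does not depend on $\fkp$. Indeed, let $V_0=E^N$ and $L_0=\calO_E^N$ with the standard form. Let $K_0$ be the stabilizer of $L_0$ outside $S$, and the image of $K_S$ under an isometry $V_S\cong V_{0,S}$ at $S$. Since $\eta(\fkc\fkp)=1$, we have $\fkc\fkp=a\,\mathrm{Nm}(\fkb)$ with $a\in F$ totally positive and $\fkb$ a fractional ideal of $E$. After scaling the form by $a$, the lattice $\fkb L_0$ is $\fkc\fkp$-modular. So the scaled space is $V'$, and $\fkb L_0$ is in the genus of $L'$. Thus $\rmU(V')=\rmU(V_0)$, and $K'$ is conjugate to $K_0$ by an element carrying $\fkb L_0$ to $L'$ outside $S$. We use such an element to identify $\Sh'$ with
$$\Sh_0=\rmU(V_0)(F)\backslash\rmU(V_0)(\A_{F,f})/K_0.$$

\section{Supersingular cycles as boundaries}

\subsection{Statement of the result}
For a prime $v$ of $\calO$, let $B_v\subset\Ch^k(\calX_v)$ be the span of the groups $i^*\Ch^k(\calX^\sharp_v)$, over all morphisms (\ref{eq:embedding}) with $\mathrm{rank}\,L^\sharp>4k$. We will see in Lemma \ref{lem:small} that these cycles have class zero in $\overline\sfH$. Put
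$$\mathscr C=\mathrm{coker}\Big(\bigoplus_vB_v\rightarrow\Ch^m(\calX)\Big)_\C.$$
Let $\calA$ be the space of functions on $\Sh_0$ spanned by the $\pi^{K_0}$, where $\pi$ runs over the automorphic representations of $\rmU(V_0)$ which are trivial at infinity and for which $L^S(s,\pi)$ is holomorphic and non-zero at $s=1$.

\begin{thm}\label{thm:boundary}
For all but finitely many good $\fkp$, and all $f\in\calA$, the cycle $Y_\fkp(f)$ is defined over $\calO/\fkp$ and is zero in $\mathscr C$.
\end{thm}

\subsection{The generating series}
Let $H=\rmU(m,m)$ over $F$, with Siegel parabolic $P=\{n(b)d(a)\}$, where $b$ is hermitian and $a\in GL_m(E)$. Let $\psi$ be the standard additive character of $\A_F/F$, and let $\chi$ be a Hecke character of $E$ restricting to $\eta$. The Weil representation of a hermitian space of dimension $r$ is taken with respect to $\chi^r$, so that
$$\omega(n(b)d(a))\phi(x)=\psi(\tr bT(x))\,\chi^r(\det a)\,|\det a|_E^{r/2}\,\phi(xa).$$
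For each finite $v$ there is a hyperspecial subgroup $U_v\subset H(F_v)$ which preserves the line spanned by the characteristic function of $\Lambda_v^m$, for every $\fkc$-modular lattice $\Lambda_v$. At almost all $v$ it is the standard one and it acts trivially on this line. Let $\nu$ be the character by which $U^S$ acts in the case of $L$.

Write $g\in H(\A_F)$ as $g_\infty g_S\,n(b)d(a)u$, where $a$ and $b$ are finite adelic matrices away from $S$, and $u\in U^S$. We set
\begin{equation}\label{eq:coefficient}
Z_T(g,\phi)=W_T(g_\infty)\,\psi(\tr bT)\,\chi^N(\det a)\,|\det a|_E^{N/2}\,\nu(u)\,Z(T,a\calO^m,\omega(g_S)\phi).
\end{equation}
Here $W_T$ is the holomorphic Whittaker function of weight $N$, defined by the Gaussian of a definite space. The expression does not depend on the decomposition of $g$, since $\calZ(T,M)$ is empty unless $T$ is divisible by $\fkc$ on $M$.

On the generic fiber, $\sum_TZ_T$ is Kudla's generating series. We need the following theorem for the varieties $\calX^\sharp_E$. Automorphy, granting convergence, is \cite[Theorem 3.5]{Liu}, and convergence is provided by \cite[Theorem A]{Rau}.

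\begin{thm}[Liu, Raum]\label{thm:raum}
The image of Kudla's generating series under any linear form on $\Ch^m(\calX^\sharp_E)_\C$ converges absolutely and is a holomorphic automorphic form on $H$.
\end{thm}

\begin{prop}\label{prop:modular}
For every linear form $\xi$ on $\mathscr C$, there is a holomorphic automorphic form $G_{\xi,\phi}$ of weight $N$ on $H$ whose Fourier coefficients are the $\xi(Z_T(g,\phi))$. Its level does not depend on $\xi$.
\end{prop}
\begin{proof}
Let $\Lambda$ have rank greater than $4k$. Let $\phi_\Lambda$ be the product of the Gaussian and the characteristic function of $\widehat\Lambda^m$, and let $\theta_\Lambda$ be its theta series. Take for $K^\sharp_S$ the stabilizer of $L^\sharp_S$ and of $\phi\otimes\phi_{\Lambda,S}$. By the definition of $\mathscr C$, the form $\xi\circ i^*$ kills the vertical cycles of $\calX^\sharp$, so it factors through $\Ch^m(\calX^\sharp_E)_\C$. By (\ref{eq:pullback}) and Theorem \ref{thm:raum}, the product of $\theta_\Lambda$ with the formal series $G=\sum_T\xi(Z_T)$ is a holomorphic automorphic form.

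Fix $\Lambda_2$ of rank $2$ and put $h(g)=\omega(g)\phi_{\Lambda_2}(0)$. By the Iwasawa decomposition, $h$ has no zeros. For large $j$, the Siegel--Weil formula in the convergent range \cite{Ich} shows that the average of $\theta_\Lambda$ over the genus of $\Lambda_2^{\oplus j}$ is the absolutely convergent series
$$\mathscr E_j(g)=\sum_{\gamma\in P(F)\backslash H(F)}h(\gamma g)^j.$$
So $G_j=G\mathscr E_j$ is automorphic for all large $j$. For fixed $g$, the numbers $\mathscr E_j(g)$ do not vanish for all large $j$, because their generating function in $j$ has a pole at $h(g)^{-1}$. Since $G_j\mathscr E_{j'}=G_{j'}\mathscr E_j$, the quotients $G_j/\mathscr E_j$ glue to a holomorphic function of weight $N$ on $H(F)\backslash H(\A_F)$, of level depending only on $\phi$. It is an automorphic form by Koecher's principle. For fixed $g_f$, the formal Fourier series supported on semidefinite $T$ form an integral domain, so its Fourier expansion is $G$.
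\end{proof}

\subsection{Primitive parts as orthogonal projections}
Let $\fkp$ be a good prime at which $\psi$ and $\chi$ are unramified. Then $U_\fkp$ is the stabilizer of a self-dual lattice $\mathbb X\oplus\mathbb Y$, where $P$ stabilizes the span of $\mathbb X$. The stabilizer $U'_\fkp$ of $\mathbb L=p^{-1}\mathbb X\oplus\mathbb Y$ is a second hyperspecial subgroup. Let $e_\fkp$ be the operator of averaging over $U'_\fkp$. In classical terms it corresponds to the Hecke operator $T(p)$ of similitude $p$, and the next computation is of the kind familiar from the action of $T(p)$ on theta series.

\begin{lem}\label{lem:average}
Let $G=G_{\xi,\phi}$, and let $g$ be as in (\ref{eq:coefficient}) with $u_\fkp=1$. The $T$-th Fourier coefficient of $e_\fkp G$ at $g$ is zero unless $T$ is divisible by $\fkp$ on $a\calO^m$. In that case, up to a positive constant depending only on $\fkp$, it is obtained from $\xi(Z_T(g,\phi))$ by replacing $Z$ with $P_\fkp Z$.
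\end{lem}
\begin{proof}
The first statement holds because $U'_\fkp$ contains $n(b)$ whenever $pb$ is integral. The set $U'_\fkp/(U_\fkp\cap U'_\fkp)$ is the set of Lagrangian subspaces of $\mathbb L/p\mathbb L$. Such a subspace meets $p^{-1}\mathbb X/\mathbb X$ in a subspace $a'\mathbb X/\mathbb X$, of dimension $j$ say. There are $p^{(m-j)^2}$ Lagrangians with this intersection, and they are represented in $H(F_\fkp)/U_\fkp$ by elements $n(b)d(a')$ with $pb$ integral. If $T$ is divisible by $\fkp$ on $a\calO^m$, the factor $n(b)$ does not change the coefficient. We have $\chi_\fkp(p)=-1$ and $N=2m-1$. So by (\ref{eq:coefficient}) the lattice $aa'\calO^m$ occurs with weight
$$p^{(m-j)^2}(-1)^{jN}p^{jN}=p^{m^2}(-1)^jp^{j(j-1)}=p^{m^2}\mu(\mathbb F_{p^2}^{\,j}).\qedhere$$
\end{proof}

\begin{prop}\label{prop:vanishing}
For all but finitely many good $\fkp$, we have $P_\fkp Z(T,M,\phi)=0$ in $\mathscr C$ for all $\phi$, all $M$, and all $T$ divisible by $\fkp$ on $M$.
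\end{prop}
\begin{proof}
We first fix $\xi$ and $\phi$, and show that $e_\fkp G=0$ for almost all $\fkp$. Since $H(F_\fkp)=P(F_\fkp)U'_\fkp$, Lemma \ref{lem:average} gives all the Fourier coefficients of $e_\fkp G$. By Lemma \ref{lem:primitive} (1), the singular ones vanish identically on $H(\A_F)$, so $e_\fkp G$ is cuspidal. By Lemma \ref{lem:primitive} (3), we have $e_\fkq e_\fkp G=0$ for $\fkq\neq\fkp$.

Let $G^\circ$ be the cuspidal projection of $G$. This projection commutes with right translation, so $e_\fkp G=e_\fkp G^\circ$. Let $G_\fkp$ be the average of $e_\fkp G^\circ$ over $U_\fkp$. The $G_\fkp$ are holomorphic cusp forms of a fixed weight and level. Averaging operators are orthogonal projections, and those at different places commute. Therefore
$$\langle G_\fkp,G_\fkq\rangle=\langle G^\circ,e_\fkp e_\fkq G^\circ\rangle=0\quad(\fkp\neq\fkq),\qquad\langle G_\fkp,G^\circ\rangle=\|e_\fkp G^\circ\|^2.$$
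Pairwise orthogonal vectors in a finite dimensional space are almost all zero. Hence $e_\fkp G=0$ for almost all $\fkp$.

It remains to make the exceptional set uniform. For fixed $\phi$, the forms $G_{\xi,\phi}$ lie in a finite dimensional space, so finitely many $\xi$ suffice. The map $\phi\mapsto e_\fkp G_{\xi,\phi}$ is $H(F_S)$-equivariant. So it is enough to know that, for $v\in S$, the $K_v$-invariants of the Weil representation are finitely generated over $H(F_v)=GL_{2m}(F_v)$.

Up to a twist, this Weil representation is the Schwartz space of $N\times2m$ matrices. Filter it by rank. The group $K_v\times GL_{2m}(F_v)$ has finitely many orbits on the matrices of rank $r$. The $K_v$-invariant functions on one orbit are parabolically induced from $GL_r\times GL_{2m-r}$. The inducing representation is compactly induced from the trivial representation of a compact open subgroup on the first factor, and is a character on the second. Parabolic induction preserves finite generation by a theorem of Bernstein \cite{BD}, which finishes the proof.
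\end{proof}

\subsection{Proof of Theorem \ref{thm:boundary}}
For a subspace $W\subset V_0$ of dimension $m$ and $g\in\rmU(V_0)(\A_{F,f})$, let $r_{W,g}$ be the function on $\Sh_0$ whose Petersson product with $f$ is the period
$$\int_{\rmU(W^\perp)(F)\backslash\rmU(W^\perp)(\A_{F,f})}f(hg)\,dh.$$

\begin{lem}\label{lem:periods}
The span of the $r_{W,g}$ contains $\calA$.
\end{lem}
\begin{proof}
The span is stable under the Hecke algebra of $K_0$. So it is enough to show that a non-zero vector $f$ in one of the representations $\pi$ defining $\calA$ has a non-zero period.

The theta lift of $\pi$ to $H$ is non-zero. If the lift to a smaller group $\rmU(j,j)$ is non-zero, this is the tower property. Otherwise we apply \cite[Theorems 1.2 and 1.3]{GQT}, in the case where the dimension goes up by one. It says that the lift is non-zero if the local lifts are non-zero and the standard $L$-function does not vanish at $1$. The local lifts are non-zero at infinity because the Gaussian is invariant, at split places by \cite{Min}, and at inert places because $\pi_v$ is spherical \cite[Chapter 5]{MVW}.

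As $f$ generates $\pi$, some theta lift of $f$ itself has a non-zero Fourier coefficient. Unfolding this coefficient shows that a translate of $f$ has a non-zero period over $\rmU(W_1^\perp)$, for some $W_1$ of dimension at most $m$. The restrictions of the translates of $f$ to $\rmU(W_1^\perp)$ span a semisimple representation which is not orthogonal to the constants, and which therefore contains them. So some translate has a non-zero period over $\rmU(W^\perp)$, for any $W\supset W_1$ of dimension $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
By Lemma \ref{lem:periods} it is enough to treat finitely many functions $r_{W,g}$. Fix one of them. For almost all $\fkp$, the lattice $W\cap gL_0$ is self-dual at $\fkp$. We pass to $V'$ and $\Sh'$ as in \S\ref{sec:supersingular}, and still write $(W,g)$ for the corresponding pair. Then $W\cap gL'$ is $\fkp$-modular at $\fkp$.

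Choose an isomorphism $x:E^m\rightarrow W$ and let $T=T(x)$. Let $\Omega$ be the set of finite adelic $m$-tuples in $V'$ with matrix $T$, and let $\mathbf 1$ be the characteristic function of $K'g^{-1}x\subset\Omega$. By Witt's theorem and unfolding, $r_{W,g}$ is a positive multiple of
$$y\mapsto\sum_{x'\in V'^m,\ T(x')=T}\mathbf 1(y^{-1}x').$$
For $v\notin S$, Witt's theorem for modular lattices shows that the $K'_v$-orbit of $x'\in\Omega_v$ is determined by the lattice $x'^{-1}(L'_v)$. By M\"obius inversion, $r_{W,g}$ is thus a linear combination of functions $r_{T,M,\phi}$. Here $M$ contains $x^{-1}(gL')\otimes\calO$, and we only need those $M$ on which $T$ is divisible by $\fkc\fkp$. All such $M$ are $\fkp$-modular at $\fkp$. The theorem now follows from Propositions \ref{prop:vertical} and \ref{prop:vanishing}.
\end{proof}

\section{Abel--Jacobi map and Selmer groups}

\subsection{Higher Chow groups and Flach classes}
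The group $\rmH^{2k+1}_\calM(X,\Q(k+1))=\Ch^{k+1}(X,1)$ is generated by finite sums of subvarieties of codimension $k$, each equipped with a rational function, whose divisors cancel. Taking divisors on $\calX$ gives an exact sequence
\begin{equation}\label{eq:localization}
\Ch^{k+1}(X,1)\xrightarrow{(\partial_v)}\bigoplus_v\Ch^k(\calX_v)\rightarrow\Ch^{k+1}(\calX).
\end{equation}
By weights, $\rmH^{2k+1}(X_{\overline E},\Q_\ell(k+1))$ has no invariants. So the cycle class map and the Hochschild--Serre spectral sequence give the Abel--Jacobi map
$$\AJ:\Ch^{k+1}(X,1)\rightarrow\rmH^1(E,\sfH(1)).$$
Its image lies in $\rmH^1_g$ at every place \cite[Theorem B]{NN}. At a prime $v\nmid\ell$ of $\calO$, the quotient $\rmH^1(E_v,\sfH(1))/\rmH^1_f$ is the space of Frobenius invariants of $\sfH$. The image of $\AJ(\kappa)$ in this space is called its \emph{residue}. It is the cycle class of $\partial_v\kappa$, with a suitable sign convention, because cycle class maps commute with localization.

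We will use the congruence relation \cite{Wed} for our Shimura varieties, which are of PEL type. At almost every prime $p$ which splits completely in $E$, Frobenius acting on cohomology is a root of the Hecke polynomial. This polynomial has coefficients in the spherical Hecke algebra, and its degree is the dimension of the hermitian space. Up to inversion and a common factor, its roots are the Satake parameters at the relevant place of $E$.

\begin{lem}\label{lem:small}
If $N^\sharp=\mathrm{rank}\,L^\sharp>4k$, then $\rmH^j(\calX^\sharp_{\overline E},\Qlbar)$ is small for $j\leq2k$, at any level.
\end{lem}
\begin{proof}
Fix a system of spherical Hecke eigenvalues, and a prime $p$ as above. On the corresponding summand of the total cohomology, Frobenius has at most $N^\sharp$ distinct eigenvalues. The Hodge bundle is ample and Hecke equivariant. So by the hard Lefschetz theorem, an eigenvalue $\beta$ in degree $j$ gives the $N^\sharp-j$ eigenvalues $\beta,p\beta,\dotsc,p^{N^\sharp-j-1}\beta$. By purity, different $\beta$ give disjoint strings. As $2(N^\sharp-j)>N^\sharp$, there is only one $\beta$. By Chebotarev's theorem, each element of an open subgroup of $G_E$ has a single eigenvalue on the summand in degree $j$. A semisimple representation with this property is scalar.
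\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flach}]
By Theorem \ref{thm:boundary} and (\ref{eq:localization}), there is a class $\kappa=\kappa_\fkp(f)$ with
$$\partial_\fkp\kappa-Y_\fkp(f)\in B_{\fkp,\C},\qquad\partial_v\kappa\in B_{v,\C}\quad(v\neq\fkp).$$
By Lemma \ref{lem:small} and smooth proper base change, the cycles in $B_v$ have class zero in $\overline\sfH$ for $v\nmid\ell$. This proves the assertions at these places.

Let $v\mid\ell$ be a prime of $\calO$. By linearity we may consider a rational class $\kappa$ with $\partial_v\kappa\in B_v$. Add an auxiliary level prime to $\ell$, so that our stacks become smooth projective schemes over $\calO_v$. The original $\overline\sfH$ is a direct summand of the new one. Now $\partial_v\kappa$ is pulled back from the special fiber of a finite product $\calY$ of schemes $\calX^\sharp$. Tensor products of small representations are small. So the cohomology in degree $2k$ of the product of $\calY$ with any cellular scheme is small, and it maps to zero in $\overline\sfH$. Proposition \ref{prop:crystalline} gives the result.
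\end{proof}

\subsection{Reductions}\label{sec:reductions}
We return to the setting of Theorem \ref{thm:main}, with $E$ an arbitrary CM field, and we assume condition (1). The Zariski closure of $\rho(G_E)$ is reductive. Let $\mathbf G$ be the derived group of its identity component. By the Jacobson--Morozov theorem there is a homomorphism $\varphi:SL_2\rightarrow\mathbf G$ which acts irreducibly; we call it principal. It is unique up to conjugacy in $\mathbf G$. In particular $\rho$ is irreducible on every open subgroup.

Let $\mathrm{Sel}(E,\rho)\subset\rmH^1_f(E,\rho)$ be the subspace of classes which lie in $\rmH^1_e$ at each $w\in\Sigma$. The dimension of $\rmH^1_f(E_w,\rho)/\rmH^1_e(E_w,\rho)$ is at most the order of the pole of $L(s,\Pi_w)$ at $0$. Moreover, Poitou--Tate duality gives
$$\dim\rmH^1_f(E,\rho^\vee(1))-\dim\rmH^1_f(E,\rho)=n[F:\Q]-\sum_{w\mid\ell}\dim D_{\mathrm{dR},w}(\rho)/\Fil^0=r(\Pi).$$
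The last equality holds because the Hodge--Tate weights at conjugate embeddings are opposite. So Theorem \ref{thm:main} is a consequence of the following.

\begin{thm}\label{thm:selmer}
Under condition (1) of Theorem \ref{thm:main}, we have $\mathrm{Sel}(E,\rho)=0$.
\end{thm}

Suppose that $s\in\mathrm{Sel}(E,\rho)$ is non-zero, and let $S$ be the set of places of $F$ below $\Sigma$. Restriction to a finite extension is injective and preserves the local conditions. We make three preparations.

\emph{Step 1.} We arrange that $s\in\rmH^1(F,R)$ for an irreducible summand $R$ of $\Ind_{G_E}^{G_F}\rho$, and that:
\begin{equation}\label{eq:coset}
\text{$1$ is an eigenvalue on $R$ of every element of some non-empty open subset of $G_F-G_E$.}
\end{equation}
The central character of $\Pi$ restricts to $1$ or $\eta$ on $\A_F^\times$, and the infinite places show that it is $1$. So the Satake parameters at an unramified inert prime are stable under inversion and have product $1$. Since $n$ is odd, one of them is $1$. By Chebotarev's theorem, $\rho(g^2)$ has the eigenvalue $1$ for every $g\in G_F-G_E$. If $\rho\not\cong\rho^\vee$, we may therefore take $R=\Ind\rho$.

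If $\rho\cong\rho^\vee$, then $\Pi$ descends to $F$ in two ways \cite{AC}. The descents are self-dual, since $\eta$ is not the square of a character. So $\Ind\rho$ is the sum of their two Galois representations, which are orthogonal. Replace $s$ by a non-zero component in $\rmH^1(F,R)$. An orthogonal matrix of odd size and determinant $1$ has the eigenvalue $1$, so (\ref{eq:coset}) holds unless $\det R=\eta$. In that case we replace $E$ by another CM quadratic extension of $F$, and $\rho$ by the restriction of $R$.

\emph{Step 2.} We complete $\Pi$ to a representation of minimal weight. If $\Pi$ already has minimal weight, put $N=n$ and omit everything below which concerns $\Pi_2$, $\rho_2$ and $F_2$. Otherwise choose $k$ larger than all the $|a_j|$, and put $n_2=2k+1-n$, which is even.

Let $F_2/F$ be a totally real cyclic extension of degree $n_2$ with generator $\sigma$, and put $E_2=EF_2$. We take it linearly disjoint from a sufficiently large finite extension of $F$, so that some element of the open set in (\ref{eq:coset}) maps to $c\sigma\in\Gal(E_2/F)$. For each infinite place of $E$, choose an embedding $\tilde\tau$ of $E_2$ above it. Let $b_1<\dotsb<b_{n_2}$ be the integers in $[-k,k]$ other than the exponents $a_j$ of $\Pi$ at $\tilde\tau|_E$. Choose a Hecke character $\chi_2$ of $E_2$, trivial on $\A_{F_2}^\times$, with component $(z/\bar z)^{b_j}$ at $\tilde\tau\sigma^j$.

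Let $\Pi_2$ be the automorphic induction of $\chi_2$ to $E$, and let $\rho_2$ be the induced Galois representation. The representation $\Pi_2$ is cuspidal, since the $b_j$ are distinct. It is conjugate orthogonal and everywhere potentially unramified. The sum $\Pi'=\Pi\boxplus\Pi_2$ has rank $N=2k+1$ and minimal weight. Put $\rho'=\rho\oplus\rho_2$.

\emph{Step 3.} We make a solvable totally real base change of even degree, so that Assumption \ref{ass:field} holds and $\Pi'$ is unramified outside $S$. The ramification is removed by \cite[Lemma 4.1.2]{CHT}. We then adjoin $\sqrt{-q_0}$, $\sqrt{-q_1}$ and $\sqrt{-q_2}$ to the CM field, for large primes $q_i\equiv7\bmod8$ chosen in turn as follows.
\begin{itemize}
\item The primes below $S$ split in $E_0=\Q(\sqrt{-q_0})$.
\item All the primes ramified so far, including $q_0$, split in $\Q(\sqrt{-q_1})$.
\item The prime $q_1$ splits in $\Q(\sqrt{-q_2})$, and $q_2$ splits in $E_0$.
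\end{itemize}
The extension of $F$ can be kept linearly disjoint from any given finite extension. So the cuspidality of $\Pi$ and $\Pi_2$, the irreducibility of $R$, and the properties in Steps 1 and 2 are preserved. We rename the new fields $E$ and $F$.

\subsection{Choice of an inert prime}

\begin{prop}\label{prop:chebotarev}
There are infinitely many good primes $\fkp$ such that the Satake parameters of $\Pi'_\fkp$ are distinct and $s$ has non-zero image in $\rmH^1(E_\fkp,\rho)$.
\end{prop}
\begin{proof}
We look for $g$ in the open set of (\ref{eq:coset}) such that

(a) $\rho'(g^2)$ has distinct eigenvalues;

(b) $s(g)\notin(g-1)R$.

\noindent Under (a), the eigenvalue $1$ of $g$ on $R$ is simple, so the two conditions together are open. Chebotarev's theorem and Shapiro's lemma then give the proposition.

Start with an element $g_1$ which maps to $c\sigma$ and is a Frobenius element at a prime of degree one. The characteristic polynomial of $\rho_2(g_1^2)$ is $(t^{n_2/2}-\beta)(t^{n_2/2}-\beta^{-1})$, where $\beta$ is the value of $\chi_2$ at a prime of $E_2$ above it. The valuation of $\beta$ at a place of the same residue characteristic is $\pm\sum_j(-1)^jb_j\neq0$. So these eigenvalues are distinct and different from $1$.

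Let $\theta$ be the automorphism of $\mathbf G$ induced by conjugation by $g_1$. Since $\rho_2$ is potentially abelian, the image under $\rho$ of any open subgroup of $\ker\rho_2$ has Zariski closure containing $\mathbf G$. Multiplying $g_1$ on the left by an element of $\ker\rho_2$ with image $y$ changes $\rho(g_1^2)$ into $y\theta(y)\rho(g_1^2)$, and leaves $\rho_2(g_1^2)$ unchanged.

Choose $h\in\mathbf G$ such that $\mathrm{Ad}(h)\circ\theta$ fixes $\varphi$. Then $z=h\theta(h)\rho(g_1^2)$ centralizes $\varphi$, so it is a scalar. For $y=\varphi(t)h$ with $t$ diagonal, we get $y\theta(y)\rho(g_1^2)=z\varphi(t^2)$. This matrix always has the eigenvalue $1$, so $z=1$. For general $t$, its eigenvalues are distinct and different from those of $\rho_2(g_1^2)$. By Zariski density, there is an element $g_2$ close to $g_1$ which satisfies (a).

Let $\Delta=\ker\rho'$. It is normal in $G_F$ and acts trivially on $R$. The Lie algebra of $G_F/\Delta$ is reductive, and it acts semisimply on $R$ without invariants. Hence $\rmH^1(G_F/\Delta,R)=0$, and $s|_\Delta$ is a non-zero equivariant homomorphism. Its image spans $R$, by irreducibility. Since $(g_2-1)R\neq R$ and $s(\delta g_2)=s(\delta)+s(g_2)$, some $g=\delta g_2$ with $\delta\in\Delta$ satisfies (b). It still satisfies (a), and we may take the open set in (\ref{eq:coset}) to be $\Delta$-invariant.
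\end{proof}

\subsection{Proof of Theorem \ref{thm:selmer}}
We need three results from the literature.

\emph{Descent.} There is an automorphic representation $\pi$ of $\rmU(V_0)$, trivial at infinity and spherical outside $S$, whose base change is $\Pi'$. For $\Pi'=\Pi$ this is \cite[Th\'eor\`eme 5.4]{Lab}. In general we use the multiplicity formula for generic parameters \cite{Mok}, \cite[Theorem 1.7.1]{KMSW}. It says that a member of the packet is automorphic when the product of its local characters is trivial on the component group. The characters at finite places are trivial, as these places are split or $\pi_v$ is spherical. After Step 3, each character at infinity occurs an even number of times.

We choose $K_S$ so that $\pi^{K_0}\neq0$, and we fix a non-zero $f\in\pi^{K_0}$. By \cite{JS}, $f\in\calA$.

\emph{Cohomology.} Let $\sfH_\pi$ be the direct summand of $\rmH^{2k}(\Sh_K(V)_{\overline E},\Qlbar(k))\subset\sfH$ on which the Hecke operators at almost all split places act as on $\pi$. Then all the irreducible subquotients of $\sfH_\pi$ are constituents of a single one of $\rho$, $\rho^\vee$, $\rho_2$, $\rho_2^\vee$. This follows from \cite[Theorem 6.4]{Shi}, in the cases ST and END, whose hypotheses hold by Assumption \ref{ass:field}. That theorem is stated for the similitude group. Since $N$ is odd, the similitude group is generated by $\rmU(V)$ and its center, both rationally and adelically. One passes to $\rmU(V)$ by removing the Galois character of the Shimura variety of the center. Whether duals occur is a matter of convention, which will play no role.

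\emph{Supersingular classes.} If $\fkp\nmid\ell$ is good and the Satake parameters of $\Pi'_\fkp$ are distinct, then the cycle class of $Y_\fkp(f)$ is non-zero \cite[Theorem 1.1.4 (2)]{XZ}. The genericity condition of that theorem only involves the factor at $\fkp$, and it is satisfied by a regular parameter. The class lies in $\sfH_\pi$, by Hecke equivariance and because $Y_\fkp(f)$ is constant along $\calX_0$.

\begin{proof}[Proof of Theorem \ref{thm:selmer}]
Choose $\fkp\nmid\ell$ as in Proposition \ref{prop:chebotarev}, outside the exceptional set of Theorem \ref{thm:flach}. The class of $Y_\fkp(f)$ is a non-zero Frobenius invariant vector of $\sfH_\pi$. The Satake parameter $1$ belongs to $\rho$, and hence not to $\rho_2$. So the irreducible subquotients of $\sfH_\pi$ are all isomorphic to $\rho^\vee$, or all to $\rho$. The conjugate of $s$ is a class for $\rho^c\cong\rho^\vee$ with the same properties as $s$. So we may assume that we are in the first case.

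We claim that $\sfH_\pi$ is semisimple; the argument is that of \cite{Nek}. The Hodge--Tate weights of $\rho'$ are distinct. So by Sen's theorem, the elements with distinct eigenvalues on $\rho'$ are dense in a small open subgroup $\Gamma\subset G_E$. By the congruence relation, the Frobenius elements among them act semisimply on $\sfH_\pi$. By continuity, every $\gamma\in\Gamma$ acting on $\sfH_\pi$ is a root of the characteristic polynomial of $\rho^\vee(\gamma)$.

Suppose that some subquotient is a non-split extension of $\rho^\vee$ by itself. The Zariski closure of $\Gamma$ acting on it has non-zero unipotent radical, which is a $\mathbf G$-submodule of $\mathrm{End}(\rho)$. Under $\varphi$, the space $\mathrm{End}(\rho)$ is a sum of odd dimensional irreducible representations. So the radical contains an element $u\neq1$ which commutes with $\varphi(t)$ for all diagonal $t$, where we lift $\varphi$ to a Levi subgroup. For general $t$, the element $u\varphi(t)$ is not semisimple but is a root of a separable polynomial. This contradiction proves the claim.

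We can therefore choose a Galois equivariant map $\sfH\rightarrow\rho^\vee$ which is non-zero on the class of $Y_\fkp(f)$. It factors through $\overline\sfH$, because $\rho^\vee$ is irreducible and not small. Let $\kappa\in\rmH^1(E,\rho^\vee(1))$ be the image of $\kappa_\fkp(f)$. Global reciprocity gives
$$\sum_w\langle s,\kappa\rangle_w=0.$$
For $w$ above $S$ the term vanishes, as $s\in\rmH^1_e$ and $\kappa\in\rmH^1_g$. For the other $w\neq\fkp$ it vanishes, as both classes lie in $\rmH^1_f$. At $\fkp$, local duality is a perfect pairing between the two lines $\rmH^1_f(E_\fkp,\rho)$ and $\rmH^1(E_\fkp,\rho^\vee(1))/\rmH^1_f$. Both $s$ and $\kappa$ are non-zero in these lines. So exactly one term is non-zero, which is a contradiction.
\end{proof}

\appendix
\section{Crystalline Abel--Jacobi classes}

\subsection{A criterion in terms of the boundary}
In this appendix $K$ is a finite extension of $\Q_\ell$. For a scheme $\calX$ over $\calO_K$, we write $X$ for its generic fiber, $\overline X$ for its geometric generic fiber and $\calX_s$ for its special fiber. Cohomology has coefficients in $\Q_\ell(k+1)$. By a cellular scheme we mean a finite disjoint union of products of partial flag varieties.

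\begin{prop}\label{prop:crystalline}
Let $i:\calX\rightarrow\calY$ be a morphism of smooth projective $\calO_K$-schemes. Let $\kappa\in\Ch^{k+1}(X,1)$ satisfy $\partial\kappa\in i^*\Ch^k(\calY_s)$. Then there is a cellular scheme $\calG$ and a morphism $\calX\rightarrow\calG$ such that the image of $\AJ(\kappa)$ in $\rmH^1(K,C)$ lies in $\rmH^1_f$, where
$$C=\mathrm{coker}\big(\rmH^{2k}(\overline Y\times\overline G)\rightarrow\rmH^{2k}(\overline X)\big).$$
\end{prop}
\begin{proof}
We regard $\kappa$ as an element of Adams weight $k+1$ in $K_1(X)_\Q$. Write $K(\calY,\calX)$ for the homotopy fiber of $i^*$ on $K$-theory spectra. The localization sequences for $\calX$ and $\calY$ give an exact sequence
$$K_0(\calY,\calX)\rightarrow K_0(Y,X)\rightarrow\mathrm{coker}\big(K_0(\calY_s)\rightarrow K_0(\calX_s)\big).$$
By hypothesis, after replacing $\kappa$ by a multiple, its image in $K_0(Y,X)$ lifts to a class $b\in K_0(\calY,\calX)$.

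The class $b$ is given by a virtual vector bundle on $\calY$ with a trivialization on $\calX$, in the sense of \cite[\S4]{Del}. The trivialization is built from finitely many isomorphisms and short exact sequences of vector bundles on $\calX$. After twisting by an ample line bundle, each of these bundles and sequences is pulled back from a flag variety. So there is a closed immersion of $\calX$ in a cellular scheme $\calG$ such that all of them, up to isomorphism, extend to $\calG$. We replace $\calY$ by $\calY\times\calG$. An exact sequence on $\calY$ contributes nothing to the relative group. Hence $b$ is now an integral combination of the classes of triples $(\calE_1,\calE_2,\alpha)$, where the $\calE_j$ are vector bundles on $\calY$ and $\alpha$ is an isomorphism between their restrictions to $\calX$.

Let $\mathcal D$ be the projective scheme obtained by gluing two copies of $\calY$ along $\calX$. Each triple defines a vector bundle on $\mathcal D$. Subtracting the bundle defined by $(\calE_2,\calE_2,\mathrm{id})$ and taking the same combination, we obtain a class $b'\in K_0(\mathcal D)$. By functoriality of the Chern character, $\mathrm{ch}_{k+1}(b')\in\rmH^{2k+2}(D)$ is, up to a non-zero rational factor, the image of the \'etale class of $\kappa$ under the Mayer--Vietoris boundary map. In particular it vanishes on $\overline D$. The resulting element of $\rmH^1(K,\rmH^{2k+1}(\overline D))$ is, up to the same factor, the image of $\AJ(\kappa)$ under the injection $C\hookrightarrow\rmH^{2k+1}(\overline D)$.

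As $\mathcal D$ is projective, $b'$ is pulled back along a morphism from $\mathcal D$ to a cellular scheme $\calG'$. Thus $\mathrm{ch}_{k+1}(b')$ is the pullback of a class $\gamma\in\rmH^{2k+2}(G')$. Consider the exact sequence of Galois representations
$$0\rightarrow\rmH^{2k+1}(\overline D)\rightarrow\rmH^{2k+2}(\overline G',\overline D)\rightarrow\rmH^{2k+2}(\overline G')\rightarrow\rmH^{2k+2}(\overline D).$$
By \cite[Lemma 9.5]{Jan}, our element of $\rmH^1(K,\rmH^{2k+1}(\overline D))$ is represented, up to sign, by the pullback of this sequence along $\gamma$.

The relative cohomology is computed by the total complex of
$$R\Gamma(\overline G')\rightarrow R\Gamma(\overline Y)\oplus R\Gamma(\overline Y)\rightarrow R\Gamma(\overline X),$$
which comes from a commutative square of smooth proper $\calO_K$-schemes. The crystalline comparison is a functorial, Galois equivariant quasi-isomorphism of complexes \cite{Bei}. So $\rmH^{2k+2}(\overline G',\overline D)$ is crystalline. The extension of $\Q_\ell$ by $C$ defined by $\AJ(\kappa)$ is therefore a subrepresentation of a crystalline representation, and its class lies in $\rmH^1_f$.
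\end{proof}

\end{document}
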